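\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\bC}{{\bf C}}
\newcommand{\bQ}{{\bf Q}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bA}{{\bf A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\Env}{{\rm Env}}
\newcommand{\Ch}{{\rm Ch}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dv}{{\rm div}}

\begin{document}

\title{Constant scalar curvature K\"ahler metrics and geometric invariant theory: stability in a fixed projective space and quasi-projectivity of the moduli space}
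\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a projective manifold of dimension $n$ with an ample line bundle $L$. Two old problems ask us to single out the good pairs $(X,L)$. Calabi's problem is to decide whether $c_1(L)$ contains a K\"ahler metric of constant scalar curvature (a {\it cscK metric}). Mumford's is to decide whether the image of $X$ under $\vert L^k\vert$ is stable in the sense of geometric invariant theory (GIT). If one value of $k$ works for all the pairs in some class then GIT gives that class a quasi-projective moduli space. Mumford \cite{Mu} carried this out for curves and Gieseker \cite{Gi} for surfaces of general type. In higher dimensions Viehweg \cite{Vi} proved quasi-projectivity when $K_X$ is semiample, by a different method which does not test the stability of the Chow point. Some hypothesis is needed, for Koll\'ar \cite{Ko} found moduli spaces of polarised manifolds which are not quasi-projective.

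The existence of a cscK metric is the natural candidate for that hypothesis. Fujiki and Schumacher \cite{FS} constructed the moduli space of cscK manifolds with finite automorphism group as a complex analytic space. Donaldson \cite{Do1} proved that each such manifold is Chow stable for large $k$, but his bound for $k$ depends on the metric and is lost when the manifold degenerates. For Fano manifolds, the proof by Chen, Donaldson and Sun \cite{CDS} that K-stability gives a K\"ahler-Einstein metric places all the relevant degenerations in one projective space. This led to the Zariski openness of the K\"ahler-Einstein condition \cite{Do2}, \cite{Od1}, and later to quasi-projectivity of the moduli space \cite{LWX}, \cite{XZ}. The fixed projective space there comes from a lower bound on Ricci curvature, which cscK metrics need not have.

For general polarisations the existence problem has now been settled, building on the estimates of Chen and Cheng \cite{CC}, by Li \cite{Li1}, Boucksom and Jonsson \cite{BJ4}, Darvas and Zhang \cite{DZ} and Trusiani \cite{Tr}. The answer is a uniform version of K-stability (for the original version see \cite{Liu}). This condition involves all powers of $L$ at once. The natural conclusion to draw from it in a family is that the cscK locus is the complement of a countable union of subvarieties, as in the work of Dervan \cite{De}. In this paper we show that one power of $L$, depending only on the Hilbert polynomial, is enough.

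Fix a polynomial $h$ of degree $n\geq 1$. Let $\fP_h$ be the class of pairs $(X,L)$ where $X$ is a connected projective manifold, $L$ is very ample, and for all $k\geq 1$ the bundle $L^k$ has $h(k)$ independent sections and no higher cohomology. By Matsusaka's theorem, polarised manifolds with a given Hilbert polynomial are brought into such a class by taking a fixed power of $L$. Write $V=L^n$, and write $\Aut(X,L)$ for the group of automorphisms of $X$ which preserve the isomorphism class of $L$.

A {\it weighted basis of level $k$} is a basis $s_i$ of $H^0(X,L^k)$ together with integers $w_i$, the least of which is $0$. The sections $t^{w_i}s_i$ generate an ideal $\fa$ on $X\times\bA^1$. Let $G$ be the exceptional divisor of the blow-up of $X\times \bP^1$ along $\fa$ and put $e(\fa)=-(kL-G)^{n+1}$. By Mumford's criterion (\cite{Mu}, Theorem 2.9), $(X,L^k)$ is Chow stable if and only if the mean of the $w_i$ exceeds $e(\fa)/((n+1)Vk^n)$ whenever the weights are not all zero. Our main result is

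\begin{thm}\label{main}
There are $\delta>0$ and $k_0$, depending only on $h$, such that the following conditions on $(X,L)\in\fP_h$ are equivalent.
\begin{enumerate}
\item $\Aut(X,L)$ is finite and $c_1(L)$ contains a cscK metric.
\item For every $k\geq k_0$, every weighted basis of level $k$ satisfies
\begin{equation}\label{mainineq}
\frac{1}{h(k)}\sum_i w_i\ \geq\ \Big(1+\frac{\delta}{k}\Big)\frac{e(\fa)}{(n+1)Vk^n}.
\end{equation}
\item Every weighted basis of the single level $k=k_0$ satisfies (\ref{mainineq}).
\end{enumerate}
In particular, all pairs satisfying the first condition are Chow stable at every level $k\geq k_0$.
\end{thm}

\begin{cor}\label{moduli}
The pairs in $\fP_h$ which have finite automorphism group and admit a cscK metric form a Zariski open subset of the Hilbert scheme. They have a coarse moduli space which is a quasi-projective scheme.
\end{cor}

Thus Mumford's construction works for all cscK manifolds with finite automorphism group, and the existence of the metric is decided by a finite-dimensional test. By the theorems of Aubin and Yau the result applies to all canonically polarised manifolds and all polarised Calabi-Yau manifolds. As far as we know, the uniformity of $k_0$ is new in arbitrary dimension even in those cases. By Zhang's theorem \cite{Zh} it says that balanced metrics exist from a fixed level onwards.

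There are some limitations. We obtain $k_0$ by Noetherian induction and have no explicit value for it. The hypothesis on automorphisms cannot be dropped \cite{OSY}, and neither can smoothness \cite{Od2}. We say nothing about compactifications, and it is known that those given by GIT need not stabilise as $k$ grows \cite{WX}. We use the existence theory quoted above, in the form stated in Section 2.2. The result of \cite{Tr} is needed only to pass from the third condition in Theorem \ref{main} to the first.

\

We next describe the two inequalities on which the proof rests. Both are statements of algebraic geometry, valid for all members of $\fP_h$. A weighted basis of level $k$ defines a test configuration $\phi$. This has a norm $J(\phi)=e(\fa)/((n+1)Vk^{n+1})$ and a K-energy $\Ent(\phi)+R(\phi)$. The entropy $\Ent(\phi)\geq 0$ is an average of log discrepancies, and $R(\phi)$ is at most a multiple of $J(\phi)$ in size. The definitions are recalled in Section 2. Let $\ell_k(\fa)$ be the codimension of $H^0(X\times\bA^1,L^k\otimes\fa)$ in $H^0(X,L^k)[t]$ and put
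$$ \Ch_k(\fa)=\frac{\ell_k(\fa)}{h(k)}-kJ(\phi). $$
Since $\ell_k(\fa)\leq\sum w_i$, the inequality (\ref{mainineq}) follows from $\Ch_k(\fa)\geq\delta J(\phi)$.

For a fixed test configuration with reduced central fibre, Riemann-Roch shows that $\Ch_k$ tends to half the K-energy. Our difficulty is that $\phi$ varies with $k$, and may be so complicated that all the terms in the Riemann-Roch formula have the same order. The first inequality shows that a complicated configuration cannot destabilise.

\begin{thm}\label{entropy}
There are $C$ and $k_1$, depending only on $h$, such that every weighted basis of level $k\geq k_1$ satisfies
$$ \Ent(\phi)\leq C\big(J(\phi)+\max(\Ch_k(\fa),0)\big). $$
\end{thm}

The second recovers the sharp constant. A smooth model $\cX$ of $X\times\bP^1$, which need not resolve $\fa$, sees a part $\Ent_{\cX}(\phi)\leq\Ent(\phi)$ of the entropy.

\begin{thm}\label{RR}
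Fix a bounded family of smooth models of members of $\fP_h$, and numbers $d,Q,\epsilon>0$. There is a $k_2$ with the following property. If $\cX$ is a model of $(X,L)$ in the family, and a weighted basis of level $k\geq k_2$ has $J(\phi)\leq d$ and $\Ent(\phi)\leq Q$, then
$$ \Ch_k(\fa)\geq\frac12\big(\Ent_{\cX}(\phi)+R(\phi)\big)-\epsilon. $$
\end{thm}

These are proved in Sections 3 and 4 by reduction to positive characteristic. Smoothness enters through the flatness of Frobenius. Theorem \ref{entropy} is a global and quantitative relative of Lech's inequality \cite{Le}, whose relevance to stability was pointed out by Mumford \cite{Mu}. Theorem \ref{RR} belongs with the Riemann-Roch inequalities of Koll\'ar and Matsusaka \cite{KM}, but it has the exact second coefficient and allows an arbitrary base scheme.

In Section 5 we show that, over a Zariski open set, a bounded family of models sees enough of the entropy. For this we adapt the quantised K-energy of \cite{DZ}, and the argument is in the spirit of that of Blum and Liu \cite{BL} for Fano varieties. Theorem \ref{main} and Corollary \ref{moduli} are deduced in Section 6.

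\section{Test configurations and their functionals}

\subsection{Notation}

We follow \cite{BHJ}, \cite{BJ1}. The class $\fP_h$ is parametrised by an open subscheme $B$ of the Hilbert scheme of $\bP^{h(1)-1}$. So we can fix an integer $a$ such that $(a-n)L\pm K_X$ is very ample for all $(X,L)\in\fP_h$. Also $H^0(L^k)$ is spanned by products of sections of $L$ once $k$ exceeds a bound depending only on $h$. Put $a_0=V/n!$ and $S=-nK_X\cdot L^{n-1}/V$, so that
\begin{equation}\label{hk}
h(k)=a_0k^n\Big(1+\frac{S}{2k}+O(k^{-2})\Big).
\end{equation}

A {\it model} is a normal projective variety $\cX$ with a $\bC^*$-equivariant birational morphism to $X\times\bP^1$ which is an isomorphism away from $t=0$. We call it {\it smooth} if $\cX$ is smooth and the central fibre $\cX_0$ has simple normal crossing support. We write $F$ for a general fibre over $\bP^1$, and use the same symbol for a divisor and its pull-backs. A {\it bounded family} of smooth models is the set of fibres of finitely many smooth projective families of these, over varieties mapping to $B$.

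Let $v$ range over the non-negative rational multiples of divisorial valuations of $X$, and let $A(v)$ be the log discrepancy. Extend $v$ to $X\times\bA^1$ by $\bar v(\sum t^\lambda f_\lambda)=\min(\lambda+v(f_\lambda))$. A $\bQ$-Cartier divisor $D$ supported on the central fibre of a model defines a {\it model function} $f(v)=\bar v(D)$, and we write $\cL_f=L+D$. Let $\cH$ be the set of model functions $\phi$ for which $\cL_\phi$ is semiample over $\bP^1$. These correspond to the normal ample test configurations. A component $\Gamma$ of $\cX_0$, of multiplicity $m_\Gamma$, defines a valuation $v_\Gamma$ with $\bar v_\Gamma=m_\Gamma^{-1}{\rm ord}_\Gamma$.

For $\phi\in\cH$ there is a probability measure $\mu_\phi$ of finite support such that
$$ \int f\,d\mu_\phi=V^{-1}D\cdot\cL_\phi^n $$
for all $f$ and $D$ as above. If $\theta$ is a divisor on $X$ we put
$$ E(\phi)=\frac{\cL_\phi^{n+1}}{(n+1)V},\qquad J(\phi)=\sup\phi-E(\phi),\qquad \Ent(\phi)=\int A\,d\mu_\phi, $$
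$$ R_\theta(\phi)=\frac{\theta\cdot\cL_\phi^n}{V}-\frac{n\,\theta\cdot L^{n-1}}{V}E(\phi),\qquad R=R_{K_X}. $$
The functional $E$ is increasing, while $J$, $\Ent$ and $R_\theta$ are unchanged by adding constants. All are homogeneous of degree one for the scaling $\phi(v)\mapsto\tau\phi(v/\tau)$, with $\tau>0$ rational. We have $J(\phi)>0$ unless $\phi$ is constant.

For a smooth model $\cX$ let $A_{\cX}$ be the model function of the divisor $K_{\cX/X\times\bP^1}+\cX_{0,{\rm red}}-\cX_0$. Since $(\cX,\cX_{0,{\rm red}})$ is log canonical we have $A_{\cX}\leq A$, with equality at the points $v_\Gamma$. We define $\Ent_{\cX}(\phi)=\int A_{\cX}\,d\mu_\phi$. This equals $\Ent(\phi)$ if $\phi$ is defined on $\cX$. In all cases
\begin{equation}\label{entX}
\Ent_{\cX}(\phi)\leq\Ent(\phi),\qquad \Ent_{\cX}(\phi)\leq V^{-1}K_{\cX/X\times\bP^1}\cdot\cL_\phi^n .
\end{equation}

A {\it flag ideal} is a $\bC^*$-invariant ideal $\fa=\bigoplus t^\lambda\fa_\lambda$ on $X\times\bA^1$ containing a power of $t$. We write $\log\vert\fa\vert(v)=-\bar v(\fa)$. If $L^k\otimes\fa$ is globally generated then $k^{-1}\log\vert\fa\vert$ lies in $\cH$, and every non-positive element of $\cH$ has this form. This is the function $\phi$ attached to a weighted basis, and in that case $\sup\phi=0$.

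For a model function $f$ let $\Env(f)$ be the supremum of the $\chi\in\cH$ with $\chi\leq f$. Since $X$ is smooth, it is the uniform limit of an increasing sequence in $\cH$. Let $\cP\supset\cH$ be the set of these envelopes. It is preserved by rational scalings and translations. The measure $\mu_\phi$ and the functionals $E,J,R_\theta$ extend to $\cP$ by continuity, and we define $\Ent$ and $\Ent_{\cX}$ there by the same integrals.

\subsection{Results which we use}

The first three of the following facts belong to non-Archimedean pluripotential theory \cite{BJ1}, \cite{BJ2}, \cite{BJ3}. For the third see also \cite{Li2}.

\

\noindent {\bf (A)} For $\phi,\psi\in\cP$ we have $\int(\sup\phi-\phi)\,d\mu_\phi\leq(n+1)J(\phi)$ and
$$ \Delta(\phi,\psi):=E(\phi)-E(\psi)+\int(\psi-\phi)\,d\mu_\phi\geq 0. $$
On $\cH$ this is a consequence of the Hodge index theorem, and it holds in any characteristic.

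\

\noindent {\bf (B)} There is an $\alpha=\alpha(n)>0$ with the following property. If $\phi,\psi,\chi\in\cP$ all have $J\leq d$, and $aL\pm\theta$ is ample, then each of
$$ \vert J(\phi)-J(\psi)\vert,\qquad \vert R_\theta(\phi)-R_\theta(\psi)\vert,\qquad \Big\vert\int\chi\,(d\mu_\phi-d\mu_\psi)\Big\vert $$
is at most $C(n,a)\,\Delta(\phi,\psi)^\alpha d^{1-\alpha}$.

It follows that $\vert R\vert\leq CJ$. By Young's inequality it also follows that for each $\epsilon>0$ there is a $C_\epsilon$, depending only on $\epsilon$ and $h$, with
\begin{equation}\label{young}
\vert J(\phi)-J(\psi)\vert+\vert R(\phi)-R(\psi)\vert\leq\epsilon\min(J(\phi),J(\psi))+C_\epsilon\Delta(\phi,\psi).
\end{equation}

\noindent {\bf (C)} Let $f$ be a model function defined on $\cX$ and let $\chi=\Env(f)$. Then $\mu_\chi$ is supported on the points $v_\Gamma$ coming from $\cX_0$, and $\chi=f$ on its support. If $c$ is rational and $f+c>0$ then
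$$ E(\chi)=\frac{\vol(\cL_f+cF)}{(n+1)V}-c. $$

\noindent {\bf (D)} Let $\sigma(X,L)$ be the infimum of $(\Ent+R)/J$ over the non-constant elements of $\cP$. If $\sigma(X,L)>0$ then $c_1(L)$ contains a cscK metric \cite{Li1}. The group $\Aut(X,L)$ is then reductive and contains no copy of $\bC^*$, so it is finite. Conversely, if there is a cscK metric and $\Aut(X,L)$ is finite then $\sigma(X,L)>0$ \cite{BJ4}.

\

\noindent {\bf (E)} If the infimum of the same ratio over $\cH$ is positive then $\sigma(X,L)>0$ \cite{Tr}.

\

\noindent {\bf (F)} The set $U\subset B$ of pairs with finite automorphism group and a cscK metric is open in the classical topology \cite{FS}.

\subsection{Approximation by multiplier ideals}

We need a uniform version of the approximation used in \cite{BBJ}. For the properties of multiplier ideals $\cJ$ we refer to Chapter 9 of \cite{La}.

\begin{lem}\label{approx}
Given $d,Q,\eta>0$ there are integers $m,T$, depending only on these numbers and $h$, with the following property. Suppose $\phi\in\cP$ has $-1\leq\sup\phi\leq 0$, $J(\phi)\leq d$ and $\Ent(\phi)\leq Q$. Then there is a flag ideal $\fb$ containing $t^T$, with $L^m\otimes\fb$ globally generated, such that $\psi=m^{-1}\log\vert\fb\vert$ satisfies
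$$ \psi\geq\phi,\qquad \int(\psi-\phi)\,d\mu_\phi\leq\eta. $$
In particular $\Delta(\phi,\psi)\leq\eta$.
\end{lem}

First let $\phi=k^{-1}\log\vert\fa\vert$ lie in $\cH$. For $m>a$ put $\fb=\cJ(\fa^{(m-a)/k})$. Nadel vanishing over $\bA^1$ and Castelnuovo-Mumford regularity show that $L^m\otimes\fb$ is globally generated. Subadditivity gives $\fa^{m-a}\subset\fb^k$, and the log discrepancy of $\bar v$ is $A(v)+1$. Hence
\begin{equation}\label{sandwich}
\Big(1-\frac am\Big)\phi\leq\psi\leq\Big(1-\frac am\Big)\phi+\frac{A+1}{m}.
\end{equation}
A general $\phi\in\cP$ is an increasing limit of elements of $\cH$. The corresponding multiplier ideals increase, so they are eventually constant, and we get (\ref{sandwich}) again. Thus $\psi\geq\phi$, and by (A)
$$ \int(\psi-\phi)\,d\mu_\phi\leq m^{-1}\big(Q+1+a(n+1)d+a\big). $$
Fix $m$ so that this is at most $\eta$.

If $t^{T-1}\notin\fb$ then $\fb\subset({\mathfrak m}_x,t^T)$ for some point $x\in X$. The latter ideal has multiplicity $T$, so
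$$ -d-1\leq E(\phi)\leq E(\psi)\leq-\frac{T}{(n+1)Vm^{n+1}}. $$
This bounds $T$ and proves the Lemma.

\section{Proof of Theorem \ref{entropy}}

\subsection{Overview}

It helps to begin with an ideal $\fa$ of finite colength in a regular local ring of dimension $n+1$ and characteristic $p$. Let $q$ be a power of $p$, and let $\fa^{[q]}$ be the ideal generated by the $q$th powers of elements of $\fa$. Its colength is $q^{n+1}$ times that of $\fa$. Since $\fa^{[q]}\subset\fa^q$, the colength of $\fa$ is at least its multiplicity divided by $(n+1)!$. This is the well-known proof of Lech's inequality by Frobenius.

If equality nearly holds then $\fa^{[q]}$ nearly fills $\fa^q$. We will see that the same is then true for each fixed power of $\fa$. Now the multiplier ideal of $\fa$ pairs with a power of $\fa$ under Grothendieck's residue, as in the theory around the Brian\c{c}on-Skoda theorem (compare \cite{Lip}). If the power is large then the multiplier ideal must be small. So $\cJ(\fa)$ is not much bigger than $\fa$, and the gap between these two ideals measures the entropy.

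We carry this out globally, with numbers of conditions in place of colengths. The essential point is to keep all errors proportional to $\ell_k(\fa)$, which may be very small compared with $h(k)$.

In this section $C$ denotes constants depending only on $h$, and $k$ is larger than such a constant. By a {\it reduction} of a finite collection of data we mean the following. We spread the data out over a finitely generated $\bZ$-algebra and take a general closed fibre, over the algebraic closure $\kappa$ of its residue field. This preserves smoothness, intersection numbers, very ampleness, and any given finite list of exact sequences and dimensions of cohomology groups. The characteristic $p$ may depend on all the data, but our constants $C$ will not. We write $\Phi$ for the $q$th power Frobenius map. Expressions $O(q^n)$ and $o(q^{n+1})$ refer to $q\to\infty$ with everything else fixed.

\subsection{Counting conditions}

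For a vector bundle $\cG$ on $X$ and a flag ideal $\fb$ put
$$ \ell(\cG,\fb)=\sum_\lambda\dim H^0(X,\cG)/H^0(X,\cG\otimes\fb_\lambda), $$
so that $\ell_k(\fb)=\ell(L^k,\fb)$.

\begin{lem}\label{compare}
For any flag ideal $\fb$ the number $\ell(K_X\otimes L^k,\fb)$ lies between $(1-C/k)\ell_k(\fb)$ and $(1+C/k)\ell_k(\fb)$. In a reduction the same is true, for every $q$, of the numbers
$$ q^{-n-1}\ell(L^{qk},\fb^{[q]}),\qquad q^{-n-1}\ell(K_X\otimes L^{qk},\fb^{[q]}). $$
\end{lem}

First we claim that
\begin{equation}\label{macaulay}
\ell_{k+1}(\fb)\leq\frac{k+h(1)}{k+1}\,\ell_k(\fb).
\end{equation}
Each summand of $\ell_k(\fb)$ is the Hilbert function of a quotient of the polynomial ring in $h(1)$ variables $z_i$. Passing to an initial ideal, we may take the quotient to be by a monomial ideal. Let each surviving monomial $z^\gamma$ of degree $k+1$ give weight $\gamma_i/(k+1)$ to $z^\gamma/z_i$. It gives away total weight $1$, all to surviving monomials, and a monomial of degree $k$ receives at most $(k+h(1))/(k+1)$. This proves (\ref{macaulay}).

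Next, a map of bundles $\cG\to\cG'$ which is an isomorphism at the associated points of $\cO/\fb_\lambda$ is injective after tensoring with $\cO/\fb_\lambda$. If this holds for all $\lambda$ then $\ell(\cG,\fb)\leq\ell(\cG',\fb)$. Suppose that $\cG$ has rank $r$ and that, for any finite set of points, there are maps
\begin{equation}\label{twomaps}
(L^{-a})^{\oplus r}\to\cG\to(L^a)^{\oplus r}
\end{equation}
which are isomorphisms at those points. Then $r^{-1}\ell(\cG\otimes L^k,\fb)$ lies between $\ell_{k-a}(\fb)$ and $\ell_{k+a}(\fb)$, and by (\ref{macaulay}) it lies in the stated range. This applies to $\cG=K_X$.

It also applies to $\cG=\Phi_*N$, of rank $q^n$, where $N$ is $\cO_X$ or $K_X$. To see this take general sections $z_0,\dots,z_n$ of $L$. The functions $x_i=z_i/z_0$ are \'etale co-ordinates at the given points, so the monomials $x^\gamma$ with $0\leq\gamma_i<q$ are a local basis of $\Phi_*\cO_X$. Multiply them by $z_0^{n(q-1)}$ and by a general section of the globally generated bundle $N\otimes L^{qa-n(q-1)}$. This gives the first map in (\ref{twomaps}). The dual of $\cG$ is $\Phi_*(K_X^{1-q}\otimes N^{-1})$. By our choice of $a$ the same construction applies to it, and this gives the second map.

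Finally, flatness of $\Phi$ gives $\Phi_*N\otimes\fb_\lambda=\Phi_*(N\otimes\fb_\lambda^{[q]})$, and each $\fb_\lambda^{[q]}$ occurs as $q$ successive layers of $\fb^{[q]}$. So $\ell(N\otimes L^{qk},\fb^{[q]})=q\,\ell(\Phi_*N\otimes L^k,\fb)$, and the Lemma follows.

\subsection{Powers of the ideal}

Let $\fa$ be a flag ideal with $L^k\otimes\fa$ globally generated. Let $\cY$ be a smooth model on which $\fa$ becomes $\cO(-G)$, and put
$$ M=kL-G,\qquad e_0=-\frac{M^{n+1}}{(n+1)!}. $$

\begin{prop}\label{nearlech}
Suppose that $\ell_k(\fa)\leq(1+\vartheta)e_0$, where $\vartheta\geq 1/k$. Then
\begin{enumerate}
\item $\ell_{jk}(\fa^j)\leq(1+C_j\vartheta)j^{n+1}e_0$ for each $j\geq1$, where $C_j$ depends only on $j$ and $h$;
\item $\ell_k(\cJ(\fa))\geq(1-C\vartheta)e_0$.
\end{enumerate}
\end{prop}

We prove the first statement here and the second in the next subsection. Pass to a reduction. Let $\mathfrak o$ be the local ring of $\bA^1$ at $0$, and use a subscript for base change to $\mathfrak o$. The divisor $M$ is semiample over $\mathfrak o$ and ample on the generic fibre. So for large $l$ the higher cohomology groups of $lM$ on $\cY_{\mathfrak o}$, or of its twist by any fixed line bundle, have length $O(l^n)$. By Riemann-Roch the lattice
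$$ \Lambda_l=H^0(\cY_{\mathfrak o},lM)\subset H^0(X,L^{lk})\otimes{\mathfrak o} $$
has colength $e_0l^{n+1}+O(l^n)$. Consider the sublattices
$$ \Lambda'_{j,q}=H^0\big(X_{\mathfrak o},L^{jqk}\otimes(\fa^j)^{[q]}\big)\subset\Lambda_{jq}, $$
and let $\nu_j(q)$ be the length of $\Lambda_{jq}/\Lambda'_{j,q}$. By Lemma \ref{compare} and the hypothesis, $\nu_1(q)\leq C\vartheta e_0q^{n+1}+O(q^n)$. We claim that $\nu_j(q)\leq j^{n+2}\nu_1(q)+o(q^{n+1})$, so that
\begin{equation}\label{nuj}
\nu_j(q)\leq C_j\vartheta e_0q^{n+1}+o(q^{n+1}).
\end{equation}

Choose $c$ so that $t^c\in\fa$ and $M+cF$ is big. The lengths $\nu_j(q)$ can be computed in the finite-dimensional spaces $H^0(\cY,l(M+cF))$, which consist of the elements of $\Lambda_l$ that are polynomials in $t$ of degree at most $lc$. Take the valuation with values in $\bZ^{n+1}$ defined by a flag at a point of $\cY$. Let $\Sigma_l$ be its set of values on $H^0(\cY,l(M+cF))$ and let $\Omega$ be the Okounkov body \cite{LM}. The number of values on any subspace is the dimension of the subspace. We have $\Sigma_l\subset l\Omega$. For any compact set $\Omega'$ in the interior of $\Omega$, and large $l$, the set $\Sigma_l$ contains all lattice points of $l\Omega'$ \cite{KK}.

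Any $z\in\bZ^{n+1}$ is the sum $y_0+\dots+y_{j-1}$, where
$$ y_i=\big\lfloor\big(z+(i,\dots,i)\big)/j\big\rfloor $$
with the integer part taken in each co-ordinate. For all but $o(q^{n+1})$ points $z\in\Sigma_{jq}$, every $y_i$ lies in $\Sigma_q$. Exactly $\nu_1(q)$ points of $\Sigma_q$ are not values of sections lying in $\Lambda'_{1,q}$, and each map $z\mapsto y_i$ has fibres of size $j^{n+1}$. So with at most $j^{n+2}\nu_1(q)$ further exceptions, $z$ is the value of a product of $j$ such sections. These products lie in $\Lambda'_{j,q}$, which proves the claim.

By (\ref{nuj}) the colength of $\Lambda'_{j,q}$ is at most $(j^{n+1}+C_j\vartheta)e_0q^{n+1}+o(q^{n+1})$. Applying Lemma \ref{compare} to $\fa^j$ we get the first statement of Proposition \ref{nearlech}.

\subsection{The residue pairing}

We return for a moment to characteristic zero. The central fibre of $\cY$ has dimension $n$, so we can choose sections $x_0,\dots,x_n$ of $L^k\otimes\fa$ which generate $M$ on $\cY_{\mathfrak o}$. The Koszul complex of $x_0^2,\dots,x_n^2$ is exact there. Twist it by $K_{\cY/X\times\bP^1}$ and push it down to $X_{\mathfrak o}$. By local vanishing we get an exact complex, Skoda's complex,
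\begin{equation}\label{skoda}
0\to\cO\to\big(L^{2k}\otimes\cJ(\fa^2)\big)^{\oplus(n+1)}\to\cdots\to L^{(2n+2)k}\otimes\cJ(\fa^{2n+2})\to0.
\end{equation}
We also have $\cJ(\fa)\cdot\fa^{2n+1}\subset\cJ(\fa^{2n+2})$. Both facts persist in a reduction, where we keep the same names for the reduced ideals.

\

\noindent {\bf Step 1.} Pull back (\ref{skoda}) by the Frobenius map of $X_{\mathfrak o}$, which is flat, and twist by $K_X$. The connecting homomorphism of the resulting exact complex is a map
$$ {\rm Res}:H^0\big(X_{\mathfrak o},K_X\otimes L^{(2n+2)qk}\otimes\cJ(\fa^{2n+2})^{[q]}\big)\to H^n(X_{\mathfrak o},K_X)={\mathfrak o}. $$
Over the field $\kappa(t)$ the ideals are trivial, and this is the connecting map for the Koszul complex of the $x_i^{2q}$. Put
$$ \Lambda^+=H^0\big(X_{\mathfrak o},K_X\otimes L^{qk}\otimes\cJ(\fa)^{[q]}\big). $$
We conclude that ${\rm Res}(ss')\in{\mathfrak o}$ for all $s\in\Lambda^+$ and $s'\in\Lambda'_{2n+1,q}$.

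\

\noindent {\bf Step 2.} Now take the Koszul complex of the $x_i^{2q}$ on $\cY_{\mathfrak o}$, twisted so that its first term is $-qM$. Its other terms are sums of copies of $qM,3qM,\dots,(2n+1)qM$. So its connecting map
$$ \partial:\Lambda_{(2n+1)q}\to H^n(\cY_{\mathfrak o},-qM) $$
has cokernel of length $O(q^n)$. Let $\Xi$ be the image of $H^n(\cY_{\mathfrak o},-qM)$ in $H^n(X,L^{-qk})\otimes\kappa(t)$, and let $\Xi'\subset\Xi$ be the image of $\partial\Lambda'_{2n+1,q}$. By (\ref{nuj}),
\begin{equation}\label{xi}
{\rm length}(\Xi/\Xi')\leq C\vartheta e_0q^{n+1}+o(q^{n+1}).
\end{equation}

\noindent {\bf Step 3.} Over $\kappa(t)$, multiplication by a section $s$ of $K_X\otimes L^{qk}$ maps the complex of Step 2 to that of Step 1. So the Serre pairing of $s$ with $\partial s'$ is ${\rm Res}(ss')$. By Step 1, $\Lambda^+$ is contained in the lattice dual to $\Xi'$.

By relative duality for $\cY_{\mathfrak o}$, the lattice dual to $\Xi$ is $H^0(\cY_{\mathfrak o},K_{\cY/\bP^1}+qM)$. This has colength $e_0q^{n+1}+O(q^n)$ in $H^0(X,K_X\otimes L^{qk})\otimes{\mathfrak o}$. The index between the two dual lattices is the length in (\ref{xi}). So the colength of $\Lambda^+$ satisfies
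$$ \ell\big(K_X\otimes L^{qk},\cJ(\fa)^{[q]}\big)\geq(1-C\vartheta)e_0q^{n+1}-o(q^{n+1}). $$
Lemma \ref{compare} now gives the second statement of Proposition \ref{nearlech}.

\subsection{Conclusion of the proof}

Let $\fa$ and $\phi$ come from a weighted basis of level $k$, in characteristic zero. We may assume that $J(\phi)>0$, since otherwise $\phi=0$. We have $M=k\cL_\phi$ and $e_0=a_0k^{n+1}J(\phi)$. Let $\vartheta$ be the larger of $1/k$ and $\ell_k(\fa)/e_0-1$. By (\ref{hk}),
\begin{equation}\label{theta}
k\vartheta J(\phi)\leq C\big(J(\phi)+\max(\Ch_k(\fa),0)\big).
\end{equation}

Consider the numbers $\Pi(j)=\ell(K_X\otimes L^{jk},\cJ(\fa^j))$ for $j\geq1$. The first part of Proposition \ref{nearlech} allows us to apply the second part to $\fa^j$, at level $jk$. We also have $\fa^j\subset\cJ(\fa^j)$. Together with Lemma \ref{compare} this gives
\begin{equation}\label{values}
\vert\Pi(j)-e_0j^{n+1}\vert\leq C\vartheta e_0\qquad(j=1,\dots,n).
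\end{equation}
On the other hand, Kawamata-Viehweg vanishing over $\bP^1$ gives
$$ \Pi(j)=\chi(X\times\bP^1,K_{X\times\bP^1}+jkL)-\chi(\cY,K_{\cY}+jM) $$
for all $j\geq1$. The right hand side is a polynomial in $j$ which vanishes at $j=0$. By Riemann-Roch it has the form
$$ e_0j^{n+1}-\frac{(K_{\cY/X\times\bP^1}+K_X)\cdot M^n}{2\,n!}\,j^n+\cdots. $$
Lagrange interpolation and (\ref{values}) bound the coefficient of $j^n$ by $C\vartheta e_0$. By (\ref{entX}) we have $K_{\cY/X\times\bP^1}\cdot M^n\geq Vk^n\Ent(\phi)$, and by (B) we have $\vert K_X\cdot M^n\vert\leq Ck^nJ(\phi)$. Hence $\Ent(\phi)\leq Ck\vartheta J(\phi)$. With (\ref{theta}), this proves Theorem \ref{entropy}.

\section{Proof of Theorem \ref{RR}}

\subsection{Overview}

We need an upper bound, correct to second order, for the number of sections of a line bundle $M$ on some uncontrolled blow-up of $\cX$. We embed a twist $\cG$ of $\Phi_*\cO_{\cX}$ in a trivial bundle of the same rank. Sections of $\cG\otimes M$ are sections of a $q$th power, so as $q\to\infty$ they are counted by a volume, with no error term. The cokernel lives on a divisor, so a first order estimate is enough for it. The class $K_{\cX}/2$ appears as the slope of $\Phi_*\cO_{\cX}$.

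The weights $w_i$ may be very much larger than $k$. For this reason we truncate $\phi$ when we estimate the cokernel, and we arrange that the terms involving the largest weight cancel exactly.

After subdividing the bounded family, we can choose on each $\cX$ a divisor $H$, varying algebraically, which is the sum of a multiple of $L$ and a divisor supported on $\cX_0$. We choose it so that $H$, $H\pm K_{\cX}$ and $H+K_{\cX/X\times\bP^1}$ are very ample. Put
$$ P=(n+2)H=bL+D, $$
and let $u$ be the model function of $D$. The numbers $b$ and $\sup\vert u\vert$ are bounded in the family. In this section $C$ depends only on the family and on $d$.

Let $\eta>0$, to be fixed at the end, and let $T$ be given by Lemma \ref{approx}. Put $\phi'=\max(\phi,-T)$, which is the function of the ideal $\fa'=\fa+(t^{kT})$. We have $\phi\leq\phi'\leq\psi$, with $\psi$ as in that Lemma, so
\begin{equation}\label{trunc}
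\Delta(\phi,\phi')\leq\eta.
\end{equation}
Let $\cY$ be a smooth model dominating $\cX$ on which $\fa$ and $\fa'$ are invertible. Write $\cL=\cL_\phi$ and $\cL'=\cL_{\phi'}$. Fix an integer $c\geq kT$ with $c+k\phi-u>0$, and put
$$ M=k\cL+cF,\qquad M'=k(\cL'+TF). $$
The divisor $M'$ is nef. Terms written $O(k^j)$ have constants which may depend on $T$, but not on $c$ or the weighted basis. We assume that $k>b$.

\subsection{A resolution of the Frobenius bundle}

Choose general sections $z_0,\dots,z_{n+1}$ of $H$ and a general section $g$ of $H-K_{\cX}$. The $z_i$ define a finite map $\cX\to\bP^{n+1}$. Its ramification divisor ${\rm Ram}$ lies in the ample class $K_{\cX}+(n+2)H$. It is the degeneracy locus of general sections of the bundle of $1$-jets of $H$, so it is normal, and being connected it is prime. Put
$$ Z=\dv(g)+(n+1)\dv(z_0)+{\rm Ram}. $$
By generality $Z$ does not contain the image of any component of $\cY_0$. So its pull-back to $\cY$ is a sum $Z_1+\dots+Z_{n+3}$ of prime divisors, some of them repeated, each in one of the classes $H$, $H-K_{\cX}$, $K_{\cX}+(n+2)H$. We also make a second general choice of the same kind, giving a divisor $\tilde Z$ which has no component in common with $Z$.

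Now pass to a reduction. Put $r=q^{n+1}$ and $\cG=\Phi_*\cO_{\cX}(-qP)$. This is a vector bundle of rank $r$, and numerically
\begin{equation}\label{c1}
-c_1(\cG)=rP_q,\qquad\text{where}\quad P_q=P-\tfrac12(1-q^{-1})K_{\cX}.
\end{equation}

\begin{lem}\label{resolve}
There are inclusions $\cG\subset\cO^{\oplus r}\subset\cG(Z)$, whose composite is the natural one.
\end{lem}

The dual bundle is $\cG^*=\Phi_*\cO((1-q)K_{\cX}+qP)$. Put $x_i=z_i/z_0$ and $\omega_0=g^{q-1}z_0^{q(n+1)+1}$. The $r$ sections $\omega_0x^\gamma$, for $0\leq\gamma_i<q$, are regular sections of $(1-q)K_{\cX}+qP$ and form a basis of $\cG^*$ at the generic point. So they give $\cO^{\oplus r}\subset\cG^*$.

Write a local section of $\cG^*$ as $\omega=\sum f_\gamma^q\omega_0x^\gamma$, with rational coefficients $f_\gamma$. Let $dx=dx_1\wedge\dots\wedge dx_{n+1}$ and let ${\rm Tr}:\Phi_*K_{\cX}\to K_{\cX}$ be the trace map. Then
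$$ f_\gamma\,dx={\rm Tr}\Big(\frac{\omega}{\omega_0}\,(x_1\cdots x_{n+1})^{q-1}x^{-\gamma}\,dx\Big). $$
The form inside the trace has poles bounded by $q\big(\dv(g)+(2n+3)\dv(z_0)\big)$, so its trace has poles bounded by $\dv(g)+(2n+3)\dv(z_0)$. Since $\dv(dx)={\rm Ram}-(n+2)\dv(z_0)$, the poles of $f_\gamma$ are bounded by $Z$. Thus $\cG^*(-Z)\subset\cO^{\oplus r}\subset\cG^*$, and the Lemma follows by duality.

\

From now on we pull $\cG$ back to $\cY$, and we put $\cQ=\cO_{\cY}^{\oplus r}/\cG$. Then
\begin{equation}\label{split}
r\big((c+1)h(k)-\ell_k(\fa)\big)\leq r\,h^0(\cY,M)\leq h^0(\cY,\cG\otimes M)+h^0(\cY,\cQ\otimes M).
\end{equation}

\subsection{The two estimates}

\begin{lem}\label{mainterm}
We have
$$ \limsup_{q\to\infty}\frac{h^0(\cG\otimes M)}{r}\leq a_0(k-b)^n\Big(c+(k-b)E(\phi)+\int(b\phi-u)\,d\mu_\phi\Big). $$
\end{lem}

The pull-back $\cG$ maps injectively to $\Phi_*\cO_{\cY}(-qP)$. So $h^0(\cG\otimes M)\leq h^0(q(M-P))$, and the left hand side is at most $\vol(M-P)/(n+1)!$. By Fujita approximation, which holds in characteristic $p$ \cite{Ta}, this volume is the limit of $l^{-n-1}$ times the self-intersection of the moving part of $\vert l(M-P)\vert$.

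By our choice of $c$ the base ideal is a flag ideal. So the moving part is $l((k-b)\cL_\chi+cF)$ for some $\chi\in\cH$ with $(k-b)\chi\leq k\phi-u$. Its self-intersection is
$$ l^{n+1}(n+1)V(k-b)^n\big(c+(k-b)E(\chi)\big). $$
By (A) we have $E(\chi)\leq E(\phi)+\int(\chi-\phi)\,d\mu_\phi$, and the Lemma follows.

\begin{lem}\label{torsion}
With $P_\infty=P-\frac12K_{\cX}$ we have
$$ \limsup_{q\to\infty}\frac{h^0(\cQ\otimes M)}{r}\leq(c-kT)\big(h(k)-a_0(k-b)^n\big)+\frac{P_\infty\cdot (M')^n}{n!}+O(k^{n-1}). $$
\end{lem}

The associated points of $\cQ$ are generic points of the $Z_j$, so the equation of a divisor supported in fibres over $\bP^1$ is not a zero divisor on $\cQ$. Since $\phi\leq\phi'$ we get
$$ h^0(\cQ\otimes M)\leq h^0\big(\cQ\otimes(M'+(c-kT)F)\big)\leq h^0(\cQ\otimes M')+(c-kT)\,h^0(F,\cQ\vert_F\otimes L^k). $$
The restriction $\cG\vert_F$ is a sum of $q$ copies of $\Phi_*L^{-qb}$. So for large $q$ the last dimension is $r\,h(k)-q\,h(q(k-b))$. This accounts for the first term in the Lemma.

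To estimate $h^0(\cQ\otimes M')$, let $D_j=Z_1+\dots+Z_j$. By Lemma \ref{resolve} the sheaves $\cG(D_j)\cap\cO^{\oplus r}$ interpolate between $\cG$ and $\cO^{\oplus r}$. The $j$th quotient $\cQ_j$ is a subsheaf of $\cG(D_j)\vert_{Z_j}$. Let $r_j$ be its rank on $Z_j$. By (\ref{c1}) the divisor $\sum r_jZ_j$ is numerically $rP_q$.

Our second general choice gives a map $\cG\to\cO^{\oplus r}$ which is an isomorphism at the generic point of each $Z_j$. So $\cQ_j$ embeds in $\cO_{Z_j}(D_j)^{\oplus r}$. Projecting to suitable factors, it embeds in $\cO_{Z_j}(D_j)^{\oplus r_j}$. Thus
$$ h^0(\cQ\otimes M')\leq\sum_jr_j\,h^0(Z_j,M'+D_j). $$

The linear system of $H$ is birational on $Z_j$. So it has sections $y_0,\dots,y_n$ whose ratios form a separating transcendence basis of the function field. If $s_i$ is a basis of $H^0(Z_j,M'+D_j)$ then the products
$$ s_i^q\,y_0^{nq}\prod_{l=1}^n(y_l/y_0)^{\gamma_l},\qquad 0\leq\gamma_l<q, $$
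are linearly independent sections of $q(M'+D_j+nH)$. Also $CH-D_j-nH$ is globally generated for a suitable $C$, and $M'+CH$ is nef. Letting $q\to\infty$ in this auxiliary argument, we find that
$$ h^0(Z_j,M'+D_j)\leq\frac{(M'+CH)^n\cdot Z_j}{n!}. $$
Summing over $j$ gives $h^0(\cQ\otimes M')\leq rP_q\cdot(M'+CH)^n/n!$.

Finally, $M'$ and $H$ are nef, and the divisors $k(L+TF)-M'$ and $C(L+F)-H$ are effective. So $H^i\cdot(M')^{n+1-i}=O(k^{n+1-i})$. Replacing $M'+CH$ by $M'$ therefore costs $O(k^{n-1})$, and the Lemma is proved.

\subsection{Conclusion of the proof}

Substitute Lemmas \ref{mainterm} and \ref{torsion} in (\ref{split}). The terms involving $c$ cancel. The terms involving $T$ cancel up to $O(k^{n-1})$, because
$$ kT\big(h(k)-a_0(k-b)^n\big)=a_0k^nT\big(nb+S/2\big)+O(k^{n-1}) $$
while
$$ \frac{P_\infty\cdot(M')^n}{n!}=a_0k^n\Big(\frac{P_\infty\cdot(\cL')^n}{V}+T\big(nb+S/2\big)\Big). $$
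Dividing by $a_0k^n$ and expanding $(1-b/k)^n$, we are left with
\begin{equation}\label{almost}
\frac{\ell_k(\fa)}{a_0k^n}\geq1-kE(\phi)+(n+1)bE(\phi)-\int(b\phi-u)\,d\mu_\phi-\frac{P_\infty\cdot(\cL')^n}{V}-O(k^{-1}).
\end{equation}

We now remove the truncation. The class $P_\infty$ is a bounded linear combination of $L$, $K_X$, $F$ and two divisors supported on $\cX_0$, namely $D$ and $K_{\cX/X\times\bP^1}$. By our choice of $H$, the model functions of these two divisors are bounded combinations of elements of $\cH$ with bounded $J$. We also have $\sup\phi=\sup\phi'=0$. So (B) and (\ref{trunc}) give
$$ \big\vert P_\infty\cdot\big((\cL')^n-\cL^n\big)\big\vert\leq C\eta^\alpha, $$
where $C$ does not depend on $T$. Thus we may replace $\cL'$ by $\cL$ in (\ref{almost}), at this cost.

From the definitions,
$$ \frac{P\cdot\cL^n}{V}=(n+1)bE(\phi)-\int(b\phi-u)\,d\mu_\phi, $$
and by (\ref{entX})
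$$ \frac{K_{\cX}\cdot\cL^n}{V}\geq\Ent_{\cX}(\phi)+R(\phi)-SE(\phi)-2. $$
Hence
$$ \frac{\ell_k(\fa)}{a_0k^n}\geq kJ(\phi)\Big(1+\frac{S}{2k}\Big)+\frac12\big(\Ent_{\cX}(\phi)+R(\phi)\big)-C\eta^\alpha-O(k^{-1}). $$
Dividing by $h(k)/(a_0k^n)$ we obtain
$$ \Ch_k(\fa)\geq\frac12\big(\Ent_{\cX}(\phi)+R(\phi)\big)-C\eta^\alpha-O(k^{-1}). $$
We first choose $\eta$ small, which fixes $T$, and then take $k$ large. This completes the proof of Theorem \ref{RR}.

\section{Uniform stability in families}

Let $B'$ be an irreducible reduced closed subvariety of $B$ which meets the set $U$ of (F). It is defined over a countable algebraically closed field ${\bf k}\subset\bC$. We call a point of a variety over ${\bf k}$ {\it generic} if it lies in no proper closed subvariety defined over ${\bf k}$. By (F) the set $U\cap B'$ contains a generic point $y_0$ of $B'$. By (D) we can choose $s\in(0,1]$ with $s\leq\sigma(X_{y_0},L_{y_0})$.

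\begin{prop}\label{family}
Given $d\geq2$ and $Q>0$ there are a dense Zariski open set $B''\subset B'$ and a bounded family of smooth models with the following property. Let $(X,L)$ be a pair in $B''$, and suppose that $\phi\in\cP$ has $1\leq J(\phi)\leq d$ and $\Ent(\phi)\leq Q$. Then there is a model $\cX$ of $(X,L)$ in the family such that
$$ \Ent_{\cX}(\phi)+R(\phi)\geq\frac s2J(\phi). $$
\end{prop}

Put $\epsilon=s/6$ and fix a rational number $\beta>C_\epsilon$, with $C_\epsilon$ as in (\ref{young}). For $\psi\in\cH$ defined on a smooth model $\cX$, put $\chi=\Env(\psi+\beta^{-1}A_{\cX})$ and
$$ \Psi(\psi,\cX)=\beta\big(E(\chi)-E(\psi)\big)+R(\psi). $$
This is a version, on a fixed model, of the quantised K-energy of \cite{DZ}. Its advantage for us is that $E(\chi)$ is a volume, which can only increase under specialisation.

\

\noindent {\bf Step 1.} We claim that over the point $y_0$
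\begin{equation}\label{cert}
\Psi(\psi,\cX)\geq(s-\epsilon)J(\psi).
\end{equation}
By (C) we have $\beta(\chi-\psi)=A_{\cX}=A$ on the support of $\mu_\chi$. So
$$ \Psi(\psi,\cX)=\Ent(\chi)+\beta\Delta(\chi,\psi)+R(\psi)\geq sJ(\chi)-R(\chi)+R(\psi)+\beta\Delta(\chi,\psi). $$
Now (\ref{cert}) follows from (\ref{young}).

\

\noindent {\bf Step 2.} Apply Lemma \ref{approx} with $\eta=\epsilon/(2\beta)$, to get $m$ and $T$. The functions $\psi$ of that Lemma are determined by increasing chains of $T+1$ subspaces of $H^0(X,L^m)$, the last being the whole space. Such chains are parametrised by a scheme of finite type over $B'$, defined over ${\bf k}$.

By generic resolution of singularities and Noetherian induction, we can divide this scheme into finitely many irreducible locally closed subvarieties $W$, defined over ${\bf k}$, with the following property. Over each $W$ there is a smooth projective family of smooth models $\cX_w$ on which the $\psi_w$ are defined. The divisors corresponding to $\psi_w$ and $A_{\cX_w}$ are restrictions of divisors on the total space, and $E(\psi_w)$, $J(\psi_w)$, $R(\psi_w)$ are constant. These models form our bounded family. Let $B''$ be the complement of the closures of the images of those $W$ which do not dominate $B'$.

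If $W$ dominates $B'$ then it has a generic point $w_0$ lying over $y_0$, and (\ref{cert}) holds at $w_0$. By the semicontinuity theorem, the volume in (C) at any point of $W$ is at least its value at $w_0$. The other terms in (\ref{cert}) are constant. So (\ref{cert}) holds for $(\psi_w,\cX_w)$ at every point $w$ lying over $B''$.

\

\noindent {\bf Step 3.} Let $\phi$ be as in the Proposition. Adding a constant, we may suppose that $-1\leq\sup\phi\leq0$. Let $\psi$ be given by Lemma \ref{approx} and let $\cX$ be the corresponding model in the family. By (A),
$$ E(\chi)\leq E(\phi)+\int\big(\psi+\beta^{-1}A_{\cX}-\phi\big)\,d\mu_\phi=E(\psi)+\Delta(\phi,\psi)+\beta^{-1}\Ent_{\cX}(\phi). $$
Using Step 2 and (\ref{young}) we get
\begin{align*}
\Ent_{\cX}(\phi)+R(\phi)&\geq\Psi(\psi,\cX)+R(\phi)-R(\psi)-\beta\Delta(\phi,\psi)\\
&\geq(s-2\epsilon)J(\phi)-2\beta\Delta(\phi,\psi).
\end{align*}
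Since $2\beta\Delta(\phi,\psi)\leq\epsilon\leq\epsilon J(\phi)$, the Proposition is proved.

\section{Completion of the proofs of Theorem \ref{main} and Corollary \ref{moduli}}

\noindent {\bf Step 1:} We continue with $B'$ and $s$ as in Section 5. Fix an integer $d\geq18/s$. Let $C$ be at least as large as the constants in Theorem \ref{entropy} and in the inequality $\vert R\vert\leq CJ$, and put $Q=(2C+1)d$. Proposition \ref{family} gives an open set $B''$ and a bounded family of models.

We claim that $B''\subset U$. Take a pair in $B''$ and a non-constant $\phi\in\cP$, scaled so that $1\leq J(\phi)\leq d$. If $\Ent(\phi)>Q$ then $\Ent(\phi)+R(\phi)\geq J(\phi)$. Otherwise Proposition \ref{family} and (\ref{entX}) give $\Ent(\phi)+R(\phi)\geq(s/2)J(\phi)$. So $\sigma\geq s/2$ on $B''$, and the claim follows from (D).

\

\noindent {\bf Step 2:} Next we prove (\ref{mainineq}) on $B''$, with $\delta=s/8$ and for all $k$ beyond a fixed bound. Both sides of (\ref{mainineq}) make sense for rational weights and are homogeneous of degree one. There is nothing to prove if $J(\phi)=0$, so we may scale the weights to have $J(\phi)=d$.

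Replace each weight by its integer part. This gives a weighted basis with an ideal $\hat\fa$ and a function $\hat\phi$, where $\phi\leq\hat\phi\leq\phi+1/k$. Hence $d-1/k\leq J(\hat\phi)\leq d$ and
\begin{equation}\label{round}
\frac1{h(k)}\sum w_i-kJ(\phi)\geq\Ch_k(\hat\fa)-1.
\end{equation}
We claim that for large $k$
$$ \Ch_k(\hat\fa)\geq\frac s4(d-1)-1. $$
This is clear if $\Ch_k(\hat\fa)>J(\hat\phi)$. If not, Theorem \ref{entropy} gives $\Ent(\hat\phi)\leq Q$. Then the claim follows from Proposition \ref{family} and Theorem \ref{RR}, with $\epsilon=1$.

By our choice of $d$, the left hand side of (\ref{round}) is now at least $sd/8=\delta J(\phi)$. This is (\ref{mainineq}).

\

\noindent {\bf Step 3:} We have shown that every irreducible closed subvariety of $B$ either misses $U$, or has a dense Zariski open subset contained in $U$ on which (\ref{mainineq}) holds with uniform constants. By Noetherian induction, $U$ is a finite union of such subsets. So there are $\delta>0$ and $k_3$ such that (\ref{mainineq}) holds on the whole of $U$ for all $k\geq k_3$.

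The set $U$ is constructible and, by (F), open in the classical topology. Hence it is Zariski open.

\

\noindent {\bf Step 4:} With this $\delta$ fixed, we find a level at which (\ref{mainineq}) fails for every pair outside $U$. Let $B'$ be an irreducible closed subvariety of $B\setminus U$, and take a generic point of $B'$. By (D) and (E) there is a non-constant $\phi\in\cH$ over that point with $\Ent(\phi)+R(\phi)<\delta J(\phi)$. After scaling and adding a constant, we may suppose that $\sup\phi=0$ and that $\phi$ is given by a normal ample test configuration with reduced central fibre. Its Donaldson-Futaki invariant is then $\Ent(\phi)+R(\phi)$ \cite{BHJ}.

For $k$ large and divisible this configuration is induced by a weighted basis of level $k$. By the definition of the Donaldson-Futaki invariant,
$$ \frac1{h(k)}\sum w_i-kJ(\phi)=\frac12\big(\Ent(\phi)+R(\phi)\big)+O(k^{-1}). $$
So (\ref{mainineq}) fails for all multiples $k$ of some integer.

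The bigraded ring of the test configuration is finitely generated. It therefore spreads out to a flat family over a variety dominating $B'$, in which the weights are constant at every level. So (\ref{mainineq}) fails at the same levels on a dense Zariski open subset of $B'$. By Noetherian induction there is an integer $k_0\geq k_3$ such that (\ref{mainineq}) fails at level $k_0$ for every pair in $B\setminus U$.

Step 3 shows that the first condition of Theorem \ref{main} implies the second, and the second plainly implies the third. We have just seen that the third implies the first. If the weights are not all zero then (\ref{mainineq}) gives the strict inequality in Mumford's criterion. This finishes the proof of Theorem \ref{main}.

\

\noindent {\bf Step 5:} It remains to construct the moduli space in Corollary \ref{moduli}. Fix $k\geq k_3$ and let $\mathcal U$ be the scheme parametrising pairs $(X,L)$ in $U$ together with an embedding $X\subset\bP^{h(k)-1}$ by the complete linear system $\vert L^k\vert$. Since $U$ is Zariski open, $\mathcal U$ is a separated scheme of finite type. It is locally closed in the relative Picard scheme of the universal family of smooth subvarieties of $\bP^{h(k)-1}$.

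The Chow point defines an $SL(h(k))$-equivariant morphism from $\mathcal U$ to a projective space. It has finite fibres, because a line bundle has only finitely many $k$th roots. So by Zariski's main theorem it is quasi-affine. By Step 3 its image consists of stable points. Hence every point of $\mathcal U$ is stable for the pull-back linearisation (\cite{MFK}, Proposition 1.18), and $\mathcal U$ has a quasi-projective geometric quotient (\cite{MFK}, Theorem 1.10). The orbits are the isomorphism classes of pairs $(X,L)$, and every family of such pairs is locally induced from $\mathcal U$. So this quotient is the coarse moduli space, and Corollary \ref{moduli} is proved.

\end{document}
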